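\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rhproblem}[theorem]{RH problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\let\Re\relax\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bpsi}{\boldsymbol\psi}

\title{The normal matrix model with a monomial potential\\ at the cusp transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the normal matrix model with potential $|z|^2-\frac{2t}{d}\Re z^d$, $d\ge3$, and a cut-off, at the critical time when its droplet develops $d$ cusps of type $(3,2)$. Formal computations predict that the Painlev\'e~I equation governs this transition. For a circular cut-off we obtain the double scaling limits of the norm ratios of the planar orthogonal polynomials and of the correlation kernel at the cusps. They are described by a real, pole-free solution of
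$$u''=6u^2+s-f^2,\qquad f''=(\sigma+2u)f,$$
and the source term $f^2$ does not vanish on any interval. The limiting eigenvalue process is the same for all admissible shapes of the cut-off. The proof turns the planar orthogonality into a scalar orthogonality in one variable, which leads to a $2\times2$ Riemann--Hilbert problem for every $d$.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

\subsection{The Coulomb gas, its cusps and planar orthogonal polynomials}

Let $d\ge3$ be an integer, $N>0$ a large parameter and $D\subset\C$ a compact set. The eigenvalues of the normal matrix model with cut-off $D$, in the sense of Elbau and Felder \cite{EF}, have the joint density
\begin{equation}\label{gas}
\frac1{Z_n(D)}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^ne^{-NQ(z_j)}\quad\text{on }D^n,\qquad Q(z)=|z|^2-\frac{2t}d\Re z^d .
\end{equation}
A cut-off is needed because $Q$ is unbounded below. Any $t>0$ can be reduced to any other by rescaling $z$ and $N$, and we fix
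$$t=\frac1{d-1}.$$
Let $P_n$ be the monic orthogonal polynomials of $L^2(D,e^{-NQ}dA)$, where $dA$ is area measure, and let $h_n$ be their squared norms. Then $Z_n=n!\,h_0\cdots h_{n-1}$, and \eqref{gas} is determinantal with kernel
$$K_n(z,z')=e^{-\frac N2(Q(z)+Q(z'))}\sum_{j<n}h_j^{-1}P_j(z)\overline{P_j(z')}.$$

For suitable $D$ and $n/N\to T$, the eigenvalues fill a droplet that evolves in the time $T$ by Laplacian growth; see \cite{TBAZW,EF,BK,KLG}. Its boundary is the image of the unit circle under $rw+tr^{d-1}w^{1-d}$, where $T=r^2-tr^{2d-2}$. The evolution breaks down at $r=1$. At that time the droplet $\Omega$ is bounded by a hypocycloid, with cusps of type $(3,2)$ at the points $R_ce^{2\pi ip/d}$. The critical time and radius are
$$T_c=1-t,\qquad R_c=1+t .$$
For $d=3$ this is the standard example of a finite time singularity in Hele-Shaw flow. The problem we address is how the matrix model resolves it. From the string equations, with the cut-off disregarded, one is led to predict that $h_n/h_{n-1}$ is described near $T_c$ by a solution of the Painlev\'e~I equation $u''=6u^2+s$; see \cite{TBAZW,LTW}.

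As far as we know, there has been no rigorous treatment of this regime. The general asymptotic theory of Hedenmalm and Wennman \cite{HW}, like its recent application in \cite{BLS}, requires a smooth boundary. Singular boundary points are studied in \cite{AKMW}, but only those of a droplet that does not touch a wall, and this excludes the type $(3,2)$. The transitions in \cite{BBLM,KLY} concern merging boundaries and involve Painlev\'e~II. Bleher and Kuijlaars \cite{BK} replaced the planar inner product by a Hermitian form defined by contour integrals, which needs no cut-off. That model has been analysed before the critical time \cite{BK,KLG,BS} and after it \cite{KT}, but it is different from the probability measure \eqref{gas}.

We follow the strategy used by Byun, Forrester, Kuijlaars and Lahiry \cite{BFKL} for the spherical ensemble with two insertions, which goes back to \cite{BBLM}. One replaces the planar orthogonality by an exactly equivalent scalar orthogonality on a contour, and then analyses a $2\times2$ Riemann--Hilbert (RH) problem. In those works the contour lies in the $z$-plane. For the potential $Q$, contours in the $z$-plane lead to multiple orthogonality and to $d\times d$ problems \cite{BK,KLG}. We place the contour in the plane of the Mellin variable dual to $z$. A single weight then suffices, and the cut-off is retained exactly.

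\subsection{Statement of results}

Except in Theorem~\ref{thm:cut}, the cut-off is the disc $\mathbb D_R=\{|z|\le R\}$. Write $n=dk+l$ with $0\le l<d$, and put
$$M=\frac Nd,\quad b=R^2,\quad x_m=\frac{m+\frac12}M,\quad\beta=l-\frac{d-1}2,\quad\alpha=\alpha(x)=Nx+\beta+\frac12,$$
\begin{equation}\label{Wchi}
W(x)=\sqrt{2\pi N}\,\frac{(tM)^{2Mx}N^{-\alpha}\Gamma(\alpha)}{\Gamma(Mx+\frac12)^2},\qquad
\chi(x)=\frac1{\Gamma(\alpha)}\int_0^{Nb}y^{\alpha-1}e^{-y}\,dy .
\end{equation}

\begin{proposition}\label{prop:orth}
Let $\pi_k$ be the monic orthogonal polynomial of degree $k$ for the positive measure $M^{-1}\sum_{m\ge0}W(x_m)\chi(x_m)\delta_{x_m}$, and let $\hat h_k$ be its squared norm. Then
\begin{equation}\label{ident}
P_n(z)e^{tMz^d}=t^{-k}\sum_{m\ge0}\pi_k(x_m)\frac{(tM)^m}{m!}z^{dm+l},\qquad h_n=\sqrt{\frac\pi{2N}}\;t^{-2k-1}\,\hat h_k .
\end{equation}
\end{proposition}

By the residue theorem, $\pi_k$ is also orthogonal for the weight $W\chi\tan(\pi Mx)$ on a thin loop around $[x_0,\infty)$. The identity is elementary. For partition functions, a passage from normal matrix models to discrete ones was found by Orlov and Shiota \cite{OS}.

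The double scaling limit is $N\to\infty$ with
\begin{equation}\label{scaling}
L=\Big(\frac{8(d-2)}{3d^3}N\Big)^{1/5},\qquad n=NT_c+\frac d2\,sL,\qquad R=R_c+\frac{2\sigma}{dL^2},
\end{equation}
where $(s,\sigma)$ stays in a compact subset of $\R^2$. All error terms are uniform on such sets. To define the limits, let $\sigma_3=\operatorname{diag}(1,-1)$, let $E_{ij}$ be the matrix units, and set
$$A=\frac1{\sqrt2}\begin{pmatrix}1&i\\1&-i\end{pmatrix},\qquad
\vartheta(\xi;s,\sigma)=\tfrac45\xi^{5/2}+2\sigma\xi^{3/2}+\big(s+\tfrac32\sigma^2\big)\xi^{1/2}.$$
Powers and logarithms take their principal values.

\begin{rhproblem}\label{rhp:model}
We look for a $2\times2$ matrix $\Psi(\xi)=\Psi(\xi;s,\sigma)$ with these properties.
\begin{itemize}
\item $\Psi$ is analytic off the negative axis and the rays $\arg\xi=\pm4\pi/5$, all oriented towards $0$.
\item $\Psi_+=\Psi_-(E_{12}-E_{21})$ on the negative axis, and $\Psi_+=\Psi_-(I+E_{21})$ on the two rays.
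\item $\Psi(\xi)=O(\log|\xi|)$ as $\xi\to0$.
\item $\Psi(\xi)=F(\xi)\xi^{-\sigma_3/4}Ae^{\vartheta\sigma_3}$, where $F(\xi)=I+F_1/\xi+O(\xi^{-2})$ as $\xi\to\infty$.
\end{itemize}
\end{rhproblem}

\begin{theorem}\label{thm:model}
RH problem \ref{rhp:model} has a unique solution for all real $s,\sigma$. The restriction of $\Psi_{11}$ to $|\arg\xi|<4\pi/5$ extends to a real entire function $\psi(\xi)$. The functions
$$u=\partial_s(F_1)_{12}-\frac\sigma2,\qquad f=\frac{\psi(0)}{\sqrt\pi}$$
are real valued and real analytic on $\R^2$, and with $'=\partial_s$ they satisfy
\begin{equation}\label{system}
u''=6u^2+s-f^2,\qquad f''=(\sigma+2u)f .
\end{equation}
For each $\sigma$ the zeros of $f(\cdot,\sigma)$ are isolated. Thus $u(\cdot,\sigma)$ does not solve Painlev\'e~I on any interval.
\end{theorem}

The main results are the next three theorems.

\begin{theorem}\label{thm:norm}
In the limit \eqref{scaling},
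$$\frac{h_n}{h_{n-1}}=1-\frac{4u(s,\sigma)}{dL^2}+O(N^{-1/2}).$$
\end{theorem}

\begin{theorem}\label{thm:kernel}
For $p\in\{0,\dots,d-1\}$, $\xi<0$ and $y\in\R$, let
$$z=e^{2\pi ip/d}\Big(R+\frac{2\xi}{dL^2}+\frac{iy}{\sqrt N}\Big),$$
and define $z'$ from $p',\xi',y'$ in the same way. There is a unimodular function $c_N$ such that, in the limit \eqref{scaling},
$$\frac{2\,c_N(z)\overline{c_N(z')}}{dL^2\sqrt N}K_n(z,z')=\delta_{p,p'}\,K(\xi,\xi')\sqrt{\frac2\pi}\,e^{-y^2-y'^2}+o(1),$$
locally uniformly in $\xi,\xi'<0$ and $y,y'\in\R$, where
\begin{equation}\label{Klim}
K(\xi,\xi')=\frac{\partial_s\psi(\xi)\,\psi(\xi')-\psi(\xi)\,\partial_s\psi(\xi')}{2\pi(\xi-\xi')} .
\end{equation}
\end{theorem}

The factors $c_N$ cancel in the correlation functions. The $d$ cusps therefore carry independent copies of one limit process. Along a cusp it is the determinantal process on a half-line with kernel $K$, on the scale $N^{-2/5}$. The transverse displacements are independent Gaussians on the scale $N^{-1/2}$.

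To treat other cut-offs, parametrise $\C\setminus\Omega$ by $z=w+tw^{1-d}$, $|w|>1$. The Schwarz function of $\Omega$ and the effective potential are
\begin{equation}\label{Udef}
\mathcal S(z)=w^{-1}+tw^{d-1},\qquad\mathcal U(z)=|z|^2-R_c^2-2\Re\int_{R_c}^z\mathcal S(z')\,dz',
\end{equation}
and we put $\mathcal U=0$ on $\Omega$. The variational inequality that makes $\Omega$ the droplet at time $T_c$ is $\mathcal U\ge0$ on $D$. Since $\mathcal U<0$ on $(R_c,\infty)$, it forces $\partial D$ to pass through the cusps. We call a compact set $D\supset\Omega$ \emph{admissible} if
\begin{itemize}
\item $\mathcal U>0$ on $D\setminus\Omega$, and all points of $\Omega$ other than the cusps are interior points of $D$;
\item near each cusp, once it is rotated to $R_c$, the set $D$ has the form $\{\Re z\le R_c+\gamma(\Im z)\}$ with $\gamma(y)=O(|y|)$.
\end{itemize}
No symmetry is assumed, and $D$ may have corners at the cusps.

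\begin{theorem}\label{thm:cut}
The disc $\mathbb D_{R_c}$ is admissible. Let $D$ be any admissible set and let $n$ be as in \eqref{scaling}. Then $Z_n(D)/Z_n(\mathbb D_{R_c})\to1$, and the total variation distance between the laws \eqref{gas} for $D$ and for $\mathbb D_{R_c}$ tends to $0$. In particular, the limit process at the cusps is that of Theorem~\ref{thm:kernel} with $\sigma=0$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item By \eqref{system}, $\mathcal P=6u^2+s-u''$ satisfies $\mathcal P\mathcal P''-\frac12\mathcal P'^2=2(\sigma+2u)\mathcal P^2$. This is the second member of the Painlev\'e~XXXIV hierarchy. Dalley, Johnson and Morris \cite{DJM} proposed it as a stable replacement for Painlev\'e~I in two-dimensional gravity.
\item Equation \eqref{schr} below gives $\partial_sK(0,0)=f^2/2$, and $K(0,0)\ge0$ by Theorem~\ref{thm:kernel}. Hence $f^2$ is integrable at $s=-\infty$. In this sense Painlev\'e~I is recovered on the subcritical side of the window.
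\item We make no claim about $T>T_c$ fixed, or about the contour model of \cite{BK}.
\end{enumerate}
\end{remark}

\subsection{Overview of the rest of the paper}

Theorem~\ref{thm:model} is proved in Section~\ref{sec:model}. Section~\ref{sec:g} provides an explicit $g$-function, and Section~\ref{sec:orth} contains the proof of Proposition~\ref{prop:orth}. The steepest descent analysis in Section~\ref{sec:RH} gives Theorems~\ref{thm:norm} and~\ref{thm:kernel}. Theorem~\ref{thm:cut} is deduced in Section~\ref{sec:cut}. The letters $c,C$ denote positive constants independent of $N$.

\section{The model problem}\label{sec:model}

We prove Theorem~\ref{thm:model} by a vanishing lemma and a Lax pair, as is done for related problems in \cite{DKMVZ,IKO,CIK}.

Let $\Psi^\circ$ be the continuation of $\Psi$ from $|\arg\xi|<4\pi/5$ to $\C\setminus(-\infty,0]$. In the two remaining sectors, $\Psi=\Psi^\circ(I\mp E_{21})$ for $\pm\Im\xi>0$. On the negative axis $\Psi^\circ_+=\Psi^\circ_-(I+E_{12})$. Therefore
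\begin{equation}\label{local}
\Psi^\circ(\xi)=\widehat\Psi(\xi)\Big(I+\frac{\log\xi}{2\pi i}E_{12}\Big),\qquad\widehat\Psi\text{ entire}.
\end{equation}
Liouville's theorem gives $\det\Psi=-i$ and uniqueness. By uniqueness $\Psi(\xi)=\overline{\Psi(\bar\xi)}\sigma_3$, so $F_1$ is real and $\psi$ is real on $\R$.

\subsection{Existence}

For $|\xi|>1$ put $\Psi_0=\xi^{-\sigma_3/4}Ae^{\vartheta\sigma_3}$. For $|\xi|<1$ define $\Psi_0$ by the above formulas for $\Psi$, with $\widehat\Psi$ replaced by $A$. The problem for $\Psi\Psi_0^{-1}$ is normalised to $I$ at infinity. Its contour is the unit circle together with the parts of the two rays outside it. The jumps are analytic on each arc, have determinant one, have cyclic product $I$ at the intersection points, and tend to $I$ faster than any power of $\xi$.

For such a problem the associated singular integral operator is Fredholm of index zero \cite{Z}. It is thus invertible provided that the homogeneous problem, in which $F=O(1/\xi)$, has only the zero solution. In that case $\Psi$ exists and is analytic in $(s,\sigma)$, and $F$ has a full expansion in powers of $1/\xi$ that can be differentiated termwise.

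Let $(\psi_1,\psi_2)$ be a row of $\Psi^\circ$ for a solution of the homogeneous problem. Then $\psi_1$ is entire and $\psi_{2,+}-\psi_{2,-}=\psi_1$ on the negative axis. Since $\Re\vartheta\ge0$ for large $\xi$ with $|\arg\xi|\ge4\pi/5$, the bounds
$$\psi_1=O(\xi^{-3/4}e^{\vartheta}),\qquad\psi_2=O(\xi^{-3/4}e^{-\vartheta})$$
hold as $\xi\to\infty$ in the whole cut plane. The function $\overline{\psi_1(\bar\xi)}\psi_2(\xi)$ is $O(\xi^{-3/2})$, and its jump is $|\psi_1|^2$. Cauchy's theorem gives $\int_{-\infty}^0|\psi_1|^2\,d\xi=0$. Hence $\psi_1\equiv0$ and $\psi_2$ is entire.

In the sector $|\arg(-\xi)|\le\pi/10$ the function $\psi_2$ is bounded, and on its two sides it is $O(e^{-c|\xi|^{5/2}})$. The Phragm\'en--Lindel\"of principle, applied to $\psi_2e^{c(-\xi)^{5/2}}$, gives the same decay on the negative axis. So $\psi_2(z^2)e^{\vartheta(z^2)}$ is bounded and analytic in $\Re z>0$, and is $O(e^{-c|z|^5})$ on the imaginary axis. By Carlson's theorem it vanishes identically. This proves existence.

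\subsection{The differential equations}

Write $\mathsf p=(F_1)_{11}=-(F_1)_{22}$ and $\mathsf q=(F_1)_{12}$. The matrix $\Psi_s\Psi^{-1}$ is entire by \eqref{local}, and the expansion at infinity gives
$$F_s+F\begin{pmatrix}0&1\\ \xi&0\end{pmatrix}=\Psi_s\Psi^{-1}F,\qquad\Psi_s\Psi^{-1}=\begin{pmatrix}\mathsf q&1\\ \xi-2\mathsf p&-\mathsf q\end{pmatrix}.$$
The coefficient of $1/\xi$ in the $(1,2)$ entry of the first identity shows that
\begin{equation}\label{nu}
\nu:=u+\tfrac\sigma2=\mathsf q'=\mathsf q^2-2\mathsf p .
\end{equation}
It follows that
\begin{equation}\label{schr}
\Psi_{2j}=\Psi_{1j}'-\mathsf q\Psi_{1j},\qquad\Psi_{1j}''=(\xi+2\nu)\Psi_{1j}.
\end{equation}
For $j=1$ and $\xi=0$ this is the second equation of \eqref{system}. As $\det\widehat\Psi(0)\neq0$, the functions $f$ and $f'$ have no common zero, so the zeros of $f$ are isolated.

Next let $\mathcal G=F_{11}^2-\xi F_{12}^2$, so that $\Psi_{11}\Psi_{12}=\frac i2\xi^{-1/2}\mathcal G$. The left side is a product of two solutions of \eqref{schr} with Wronskian $-i$. Hence $\mathcal G'^2-2\mathcal G\mathcal G''+4(\xi+2\nu)\mathcal G^2=4\xi$, which gives
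$$\mathcal G=1-\frac\nu\xi+\frac{6\nu^2-\nu''}{4\xi^2}+O(\xi^{-3}).$$
At infinity $(\Psi_\xi\Psi^{-1})_{12}=\xi^{-1/2}\vartheta_\xi\,\mathcal G+O(\xi^{-2})$. The coefficient of $1/\xi$ here is
$$3\nu^2-\tfrac12\nu''-3\sigma\nu+\tfrac12s+\tfrac34\sigma^2=\tfrac12(6u^2+s-u'').$$
By \eqref{local}, the only finite singularity of $(\Psi_\xi\Psi^{-1})_{12}$ is a simple pole at $0$, with residue $\psi(0)^2/(2\pi)=f^2/2$. Equating the two numbers gives the first equation of \eqref{system}, and Theorem~\ref{thm:model} is proved. \qed

\section{Construction of the $g$-function}\label{sec:g}

By Stirling's formula, uniformly for $\Re x\ge0$ and $|x|\ge c$,
\begin{equation}\label{V}
W=\mathsf w\,e^{-MV},\qquad\mathsf w=x^\beta\big(1+O(N^{-1})\big),\qquad V=-(d-2)(x\log x-x)-2x\log t .
\end{equation}
We construct a $g$-function for $V$ of total mass $T:=k/M$, with a saturated region $[0,a]$ and a band $[a,b]$ that ends at $b=R^2$. As in \cite{DK}, the underlying measure may be negative close to the critical endpoint.

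\subsection{The parameters and the resolvent}

For $(r,\eta)$ near $(1,0)$ put $\tau=tr^{d-1}e^{-\eta/2}$ and impose
\begin{equation}\label{param}
R=r+\tau,\qquad T=r^2-(d-1)\tau^2+r\tau\eta .
\end{equation}
With $r=1+\delta$, these equations read
\begin{align*}
R-R_c&=2\delta-\tfrac t2\eta+O(\delta^2+\eta^2),\\
T-T_c&=2t\eta-2(d-2)\delta^2+O(|\delta|^3+|\delta\eta|+\eta^2).
\end{align*}
The Jacobian does not vanish at $(1,0)$. So in the regime \eqref{scaling} there is a unique nearby solution, and it satisfies
\begin{equation}\label{reta}
r=1+\frac\sigma{dL^2}+O(L^{-4}),\qquad4tM\eta=\big(s+\tfrac32\sigma^2\big)L+O(1).
\end{equation}
Define
$$a=(r-\tau)^2,\qquad\mu=\frac{r-\tau}{r+\tau},\qquad v=\Big(\frac{x-b}{x-a}\Big)^{1/2},\qquad\text{so that}\quad x=b\,\frac{1-\mu^2v^2}{1-v^2}.$$
For large $N$ we have $0<a<1<b$, and $b-a=4r\tau$. Let
$$G(x)=\log\frac{1-\mu v}{1-\mu}+(d-2)\log\frac{1+v}2-(d-1)\log\frac{1+\mu v}{1+\mu}+\frac\eta2\Big(\frac1v-1\Big).$$
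This function is analytic off $[0,b]$, and $G_+-G_-=-2\pi i$ on $(0,a)$. On $(a,b)$ we have $v_+=-v_-$, and the definition of $\tau$ gives $G_++G_-=V'$. By \eqref{param}, $G=T/x+O(x^{-2})$ at infinity.

Let $g$ be the primitive of $G$ on $\C\setminus(-\infty,b]$ with $g=T\log x+O(1/x)$. Since $MT=k$ is an integer, $e^{Mg}$ is analytic off $[0,b]$. Put $\phi=V-2g+\ell$, with the constant $\ell$ fixed by $\phi(b)=0$. Then
\begin{equation}\label{phiprime}
\phi'=2d\artanh(\mu v)-2(d-2)\artanh v-\frac\eta v,
\end{equation}
and $\phi_++\phi_-=0$ on $(a,b)$. On $(0,a)$ we have $g_+-g_-=2\pi i(T-x)$. For $\pm\Im x>0$ set
\begin{equation}\label{phia}
\mathsf e=e^{\pm2\pi iMx},\qquad\phi_a=\phi\pm2\pi i(T-x),\qquad\text{so that}\quad\mathsf e\,e^{-M\phi}=e^{-M\phi_a}.
\end{equation}
Then $\phi_a$ is analytic across $(0,a)$ and vanishes at $a$. Near $a$, \eqref{phiprime} shows that $\phi_a'$ is an odd analytic function of $1/v$ whose linear coefficient is positive and bounded away from $0$. Hence $\phi_a=-\frac43\xi_a^{3/2}$, where $\xi_a$ is conformal in a fixed neighbourhood of $a$ and positive to the left of $a$.

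A subscript $c$ will denote the limit as $N\to\infty$, in which $\eta=0$ and $\mu=(d-2)/d$. Differentiating \eqref{phiprime} gives
\begin{equation}\label{phic}
\phi_c''=-(d-2)\,v_c/x .
\end{equation}

\subsection{Normal form at the critical endpoint}

Let $\Delta$ be the Szeg\H{o} function of $\mathsf w$. Thus $\log\Delta$ is bounded and analytic in $\overline\C\setminus[a,b]$, $\Delta_+\Delta_-=\mathsf w$ on $(a,b)$, and $\Delta_\infty:=\Delta(\infty)>0$. Near $b$, both $\phi$ and $\kappa=\frac12\log\mathsf w-\log\Delta$ are odd analytic functions of $v$, and $\kappa$ is bounded uniformly in $N$. So
$$\Lambda(\zeta)=\frac{-\frac M2\phi+\kappa}{L^5v},\qquad\zeta=v^2,$$
is analytic in a fixed disc around $\zeta=0$.

\begin{lemma}\label{lem:normal}
There are real numbers $s_N=s+O(L^{-1})$, $\sigma_N=\sigma+O(L^{-2})$ and a conformal map $\xi=L^2\zeta e^{2\lambda(\zeta)}$ of a fixed neighbourhood of $b$, real on the real axis, such that
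\begin{equation}\label{normal}
-\tfrac M2\phi+\kappa=\vartheta(\xi;s_N,\sigma_N).
\end{equation}
Here $\lambda=\lambda_c+O(L^{-2})$ and $\lambda_c(0)=0$. Moreover, $\lambda$ and $L^{-2}\sigma_N$ are Lipschitz functions of $\Lambda$ in the supremum norm.
\end{lemma}

\begin{proof}
From \eqref{phiprime},
$$-\frac M2\phi=M(b-a)\int_0^v\frac{\eta+2(d-2-d\mu)v^2+\frac23(d-2-d\mu^3)v^4+\cdots}{(1-v^2)^2}\,dv .$$
We have $d-2-d\mu=2((d-1)\tau-r)/R=2(d-2)\delta/R_c+O(L^{-4})$. Together with \eqref{reta} and the value of $L$, this gives $\Lambda=\Lambda_c+O(L^{-2})$ and
$$\Lambda_c=\tfrac45\zeta^2(1+O(\zeta)),\qquad\Lambda(0)=\frac{s+\frac32\sigma^2}{L^4}+O(L^{-5}),\qquad\Lambda'(0)=\frac{2\sigma}{L^2}+O(L^{-4}).$$
Equation \eqref{normal} is equivalent to
\begin{equation}\label{normal2}
\Lambda=\tfrac45\zeta^2e^{5\lambda}+c_1\zeta e^{3\lambda}+c_0e^\lambda,\qquad c_1=\frac{2\sigma_N}{L^2},\quad c_0=\frac{s_N+\frac32\sigma_N^2}{L^4}.
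\end{equation}
Let $\mathcal H$ be the real Banach space of bounded analytic functions on a small disc that are real on the real axis. For $\Lambda=\Lambda_c$ there is a solution $(\lambda_c,0,0)$ with $\lambda_c(0)=0$. The derivative of the right side of \eqref{normal2} at this point is
$$(\dot\lambda,\dot c_1,\dot c_0)\mapsto4\zeta^2e^{5\lambda_c}\dot\lambda+\dot c_1\zeta e^{3\lambda_c}+\dot c_0e^{\lambda_c},$$
an isomorphism from $\mathcal H\times\R^2$ onto $\mathcal H$. The inverse function theorem gives a solution that depends smoothly on $\Lambda$. The estimates for $s_N$ and $\sigma_N$ follow from the first two Taylor coefficients of \eqref{normal2}.
\end{proof}

\section{One-dimensional orthogonality}\label{sec:orth}

\begin{proof}[Proof of Proposition \ref{prop:orth}]
The weight and the disc are invariant under rotation by $2\pi/d$. Hence monomials whose degrees differ modulo $d$ are orthogonal, and $P_n$ has the least norm among the monic polynomials of the form $P=\sum_{j\le k}p_jz^{dj+l}$. For such a polynomial,
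$$P(z)e^{tMz^d}=\sum_{m\ge0}\widetilde P(x_m)\frac{(tM)^m}{m!}z^{dm+l},\qquad\widetilde P(x_m)=\sum_{j\le k}p_j\frac{m(m-1)\cdots(m-j+1)}{(tM)^j}.$$
The map $P\mapsto t^k\widetilde P$ is a bijection onto the monic polynomials of degree $k$ in $x$.

Now $e^{-NQ}=|e^{tMz^d}|^2e^{-N|z|^2}$. The monomials are orthogonal for the weight $e^{-N|z|^2}$ on $\mathbb D_R$. Since $\alpha(x_m)=dm+l+1$, the squared norm of $z^{dm+l}$ is the value of $\pi N^{-\alpha}\Gamma(\alpha)\chi$ at $x_m$. Parseval's identity and \eqref{Wchi} give
$$\int_{\mathbb D_R}|P|^2e^{-NQ}dA=\sqrt{\frac\pi{2N}}\;\frac1{tM}\sum_{m\ge0}|\widetilde P(x_m)|^2W(x_m)\chi(x_m).$$
Minimising both sides proves \eqref{ident}.
\end{proof}

\section{Riemann--Hilbert analysis}\label{sec:RH}

Let $Y$ be the matrix with first column $\mathbf y=(\pi_k,\,-2\pi i\,\pi_{k-1}/\hat h_{k-1})^{\mathsf T}$ and second column
$$\frac1{2\pi iM}\sum_{m\ge0}\frac{\mathbf y(x_m)W(x_m)\chi(x_m)}{x_m-x}.$$
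It has determinant one and, by orthogonality, solves the following problem \cite{BKMM}.

\begin{rhproblem}\leavevmode
\begin{itemize}
\item $Y$ is analytic except for simple poles of its second column at the nodes $x_m$, with residues $-(2\pi iM)^{-1}(W\chi\,\mathbf y)(x_m)$.
\item $Y=(I+Y_1/x+O(x^{-2}))x^{k\sigma_3}$ as $x\to\infty$ away from the nodes.
\end{itemize}
\end{rhproblem}

We shall use the formulas
\begin{equation}\label{fromY}
\hat h_k=-2\pi i(Y_1)_{12},\qquad\frac{\hat h_k}{\hat h_{k-1}}=(Y_1)_{12}(Y_1)_{21},
\end{equation}
\begin{equation}\label{CD}
\widehat K(x,x'):=\sum_{j<k}\frac{\pi_j(x)\pi_j(x')}{\hat h_j}=\frac{\det[\mathbf y(x'),\mathbf y(x)]}{2\pi i(x-x')}.
\end{equation}
Our treatment of the poles and of the saturated region is modelled on \cite{BKMM,BL}, and that of the origin on \cite{WW}.

\subsection{Some preliminaries}

Fix a small $\varepsilon>0$ and let $\Pi=\{\Re x>0,\ |\Im x|<\varepsilon\}$. The arcs $\arg\xi=\pm4\pi/5$ from $b$ and the arcs $\arg\xi_a=\pm2\pi/3$ from $a$ cut $\Pi$ into three parts. From right to left we call them $\Pi_1,\Pi_2,\Pi_3$. Let $B_a,B_b$ be the discs of radius $\varepsilon/2$ around $a,b$. Let $B_0$ be the disc around $0$ whose radius is the multiple of $1/M$ closest to $\varepsilon/2$.

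With $J(x)=x\log(x/b)-x+b$ we have
\begin{equation}\label{chi}
|\chi(x)-\mathbf 1_{\Re x<b}|\le C(1+|x|)^Ce^{-N\Re J(x)},\qquad x\in\overline\Pi\setminus B_0 .
\end{equation}
Indeed, $\Gamma(\alpha)$ times this difference is, up to sign, the integral of $y^{\alpha-1}e^{-y}$ over $(0,Nb)$ if $\Re x\ge b$, and over $(Nb,\infty)$ otherwise. In both cases it is at most $C\sqrt N$ times the modulus of the integrand at $y=Nb$, and Stirling's formula gives \eqref{chi}. In particular $\chi=1+O(e^{-cN})$ where $\Re x\le1$.

\begin{lemma}\label{lem:signs}
If $\varepsilon$ is small and $N$ is large, then $|e^{M\phi}|\le e^{-cN}$ on $\overline{B_0}$, and outside the three discs the following bounds hold.
\begin{itemize}
\item[(1)] $|e^{M\phi}|\le e^{-cN}$ on $(0,a)$, on the arcs from $b$, and on $\partial\Pi\cap(\partial\Pi_2\cup\partial\Pi_3)$.
\item[(2)] $|\mathsf e\chi\mathsf we^{-M\phi}|\le e^{-cN(1+|x|)}$ on $(b,\infty)$, on the arcs from $a$, and on $\partial\Pi\cap(\partial\Pi_1\cup\partial\Pi_2)$.
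\end{itemize}
\end{lemma}

\begin{proof}
The functions $\phi$ and $J$ differ from their limits by $o(1)(1+|x|)$. It is therefore enough to consider the limits, and we drop the subscript $c$.

By \eqref{phic}, $\Re\phi<0$ on $[0,a)$, while $\Re\phi=0$ on $[a,b]$. On $(b,\infty)$ we have $(\phi+dJ)''=(d-(d-2)v)/x\ge2/x$. So $\phi+dJ$ is positive there and grows faster than linearly. With \eqref{chi}, this proves the claims on the real axis and near $0$.

Write $\Im\phi_+'=2\pi\rho$ on $(0,\infty)$. By \eqref{phic}, $\rho$ equals $1$ on $(0,a]$, decreases strictly on $[a,b]$, and vanishes on $[b,\infty)$. The Cauchy--Riemann equations give, locally uniformly in $x>0$,
$$\Re\phi(x\pm i\varepsilon)=\Re\phi(x)-2\pi\rho(x)\varepsilon+o(\varepsilon).$$
This proves (1) outside a fixed neighbourhood of $b$. It also proves (2) for $\Re x\le1$ outside a fixed neighbourhood of $a$.

For $\Re x\ge1$ the functions $\phi''$ and $J''$ are bounded. Hence the exponential rate in (2) at $x\pm i\varepsilon$, in units of $M$, is at most
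$$-2\pi(1-\rho(1))\varepsilon+C\varepsilon^2-(\phi+dJ)(x)\mathbf 1_{x>b},$$
which proves (2) there.

Near $a$, (2) follows from \eqref{phia}, because $\Re\phi_a>0$ for $2\pi/3\le|\arg\xi_a|<\pi$. Near $b$, (1) follows because $\phi$ is a negative multiple of $(\zeta e^{2\lambda})^{5/2}$.
\end{proof}

\subsection{Removing the poles and opening the lenses}

Let $\widetilde W=W\chi$ for $\Re x<1$ and $\widetilde W=W$ for $\Re x>1$. For $\pm\Im x>0$ put
$$U_1=I\pm\frac{\mathsf e}{1+\mathsf e}W\chi E_{12},\qquad U_2=I\mp\widetilde W^{-1}E_{21},\qquad U_3=I\mp\mathsf e\widetilde WE_{12}.$$
Outside $B_0$ we define
$$S=e^{-M\ell\sigma_3/2}\,Y\,U_1\cdots U_j\,e^{-M(g-\ell/2)\sigma_3}\qquad\text{in }\Pi_j,$$
with no factor $U$ outside $\Pi$. Then $S\to I$ at infinity.

The residue of $\pm\mathsf e/(1+\mathsf e)$ at a node is $1/(2\pi iM)$. So $YU_1$ has no poles, and its jump on the real axis is $I+W\chi E_{12}$. Multiplying out gives
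\begin{equation}\label{UUU}
U_1U_2U_3=\begin{pmatrix}(1+\mathsf e)^{-1}&0\\ \mp\widetilde W^{-1}&1+\mathsf e\end{pmatrix}\qquad\text{in }\Pi_3,
\end{equation}
and, with the real axis oriented to the right,
\begin{equation}\label{JS}
S_-^{-1}S_+=\begin{cases}
I-(\mathsf w\chi)^{-1}e^{M\phi_a}E_{21}&\text{on }(0,a)\setminus B_0,\\
\mathsf w\chi E_{12}-(\mathsf w\chi)^{-1}E_{21}&\text{on }(a,1),\\
\mathsf wE_{12}-\mathsf w^{-1}E_{21}+O(1-\chi)&\text{on }(1,b),\\
I+\mathsf w\chi e^{-M\phi}E_{12}&\text{on }(b,\infty).
\end{cases}
\end{equation}
On the arcs from $b$ and from $a$, respectively,
\begin{equation}\label{arcs}
S|_{\Pi_2}=S|_{\Pi_1}(I\mp\mathsf w^{-1}e^{M\phi}E_{21}),\qquad S|_{\Pi_3}=S|_{\Pi_2}(I\mp\mathsf w\chi e^{-M\phi_a}E_{12}).
\end{equation}
On $\partial\Pi\setminus B_0$ and on the segment $\Re x=1$, the jumps are $I+O(e^{-cN(1+|x|)})$. This follows from Lemma~\ref{lem:signs}, \eqref{chi} and \eqref{UUU}.

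To define $S$ in $B_0$, let
$$H=\frac{\Gamma(\frac12-Mx)}{\sqrt{2\pi}}(-Mx)^{Mx}e^{-Mx}=\frac1{1+\mathsf e}\cdot\frac{\sqrt{2\pi}\,(Mx)^{Mx}e^{-Mx}}{\Gamma(\frac12+Mx)},\qquad\Theta=\frac{e^{M(g-\ell/2)}}H .$$
The jumps of $e^{Mg}$ and $H$ cancel, so $\Theta$ is analytic in $B_0$, with simple zeros exactly at the nodes. By the residue condition, the matrix
$$S=e^{-M\ell\sigma_3/2}\,Y\,\Theta^{-\sigma_3}\Big(I+\sum_{x_m\in B_0}\frac{2\pi iM}{(W\chi\,\Theta'^2)(x_m)\,(x-x_m)}E_{21}\Big)$$
is analytic in $B_0$. Each coefficient in the sum is at most $N^Ce^{M\Re\phi(x_m)}=O(e^{-cN})$.

On the left half of $\partial B_0$ we have $H=1+O(1/N)$. On the right half, $H(1+\mathsf e)=1+O(1/N)$, and $|1+\mathsf e|\ge c$ by the choice of the radius. Comparing with \eqref{UUU}, we see that the jump of $S$ on $\partial B_0$ is $I+O(1/N)$.

\subsection{Global parametrix}

The matrix
$$P^\infty=v^{-\sigma_3/2}A\,\Delta^{-\sigma_3}$$
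is analytic off $[a,b]$, has the jump $\mathsf wE_{12}-\mathsf w^{-1}E_{21}$ on $(a,b)$, and tends to $A\Delta_\infty^{-\sigma_3}$ at infinity.

\subsection{Local parametrices}

In $B_a$, after the two columns are interchanged, \eqref{JS} and \eqref{arcs} are the jumps at a regular soft edge for the analytic weight $-(\mathsf w\chi)^{-1}$ and the phase $\frac43M\xi_a^{3/2}$. The Airy parametrix \cite{DKMVZ} therefore gives a matrix $P^a$ with exactly these jumps, bounded at $a$, such that $P^a(P^\infty)^{-1}=I+O(1/N)$ on $\partial B_a$.

In $B_b$ we use $\Psi=\Psi(\xi;s_N,\sigma_N)$. Its jumps correspond to replacing $\chi$ by a step function. The difference is not uniformly small, so it has to be corrected exactly. Fix $\Xi\ge1$ and set
$$\omega(\xi)=\big(\chi(x(\xi))-\mathbf 1_{\xi<0}\big)\mathbf 1_{|\xi|\le\Xi},\qquad\xi\in\R .$$
On $B_b\cap\R$ we have $NJ\ge cL\xi^2$, with $c$ independent of $\varepsilon$. So \eqref{chi} gives $\|\omega\|_1=O(L^{-1/2})$.

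We make the correction with an integrable operator, in the manner of \cite{IIKS}. Let $\bpsi$ be the first column of $\Psi^\circ$, and let $\bpsi^*$ be the second row of $(\Psi^\circ)^{-1}$. Both are entire. By \eqref{schr}, the kernel \eqref{Klim} with parameters $s_N,\sigma_N$ is
$$K(\xi,\xi')=\frac{\bpsi^*(\xi')\bpsi(\xi)}{2\pi i(\xi-\xi')}=\frac{\det[\bpsi(\xi'),\bpsi(\xi)]}{2\pi(\xi-\xi')}.$$
As $K$ is bounded on $[-\Xi,\Xi]^2$, the equation
\begin{equation}\label{neumann}
\bpsi_\omega(\xi)+\int K(\xi,\xi')\bpsi_\omega(\xi')\omega(\xi')\,d\xi'=\bpsi(\xi)
\end{equation}
is solved by a Neumann series. The solution is entire, and $\bpsi_\omega=\bpsi+O(L^{-1/2})$ locally uniformly. Put
$$X(\xi)=I+\frac1{2\pi i}\int\frac{\bpsi_\omega(\xi')\bpsi^*(\xi')\omega(\xi')}{\xi'-\xi}\,d\xi'=I+\frac{X_1}\xi+O(\xi^{-2}).$$
Equation \eqref{neumann} says that $X\bpsi=\bpsi_\omega$. Hence $X_+=X_-(I+\omega\bpsi\bpsi^*)$ and $\det X=1$. Consequently $X\Psi^\circ$ has the jump $I+(\mathbf 1_{\xi<0}+\omega)E_{12}$ on $\R$. The matrix $X_1$ depends analytically on $(s_N,\sigma_N,\omega)$, with $\omega$ in a small ball of integrable functions, and it vanishes for $\omega=0$.

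We now define
$$P^b=\mathsf E\,X(\xi)\Psi(\xi)\,e^{M\phi\sigma_3/2}\mathsf w^{-\sigma_3/2},\qquad\mathsf E=(\xi/\zeta)^{\sigma_3/4}=(Le^\lambda)^{\sigma_3/2}.$$
Then $S(P^b)^{-1}$ is analytic in $B_b$ except on the real points with $|\xi|\ge\Xi$. There $|\bpsi_\omega|\le C|\xi|^{1/4}e^{\Re\vartheta}$, so the jump differs from $I$ by at most
$$N^C|\chi-\mathbf 1_{\xi<0}|\,e^{2\Re\vartheta}\le N^Ce^{-cL\xi^2+C|\xi|^{5/2}}.$$
Since $|\xi|\le C\varepsilon L^2$ in $B_b$, this is $O(e^{-cL})$ if $\varepsilon$ is small.

Let $\mathsf p_N$ and $\mathsf q_N$ be the $(1,1)$ and $(1,2)$ entries of the traceless matrix $F_1(s_N,\sigma_N)+X_1$. They differ from $\mathsf p(s,\sigma)$ and $\mathsf q(s,\sigma)$ by $O(L^{-1/2})$. By \eqref{normal}, on $\partial B_b$,
\begin{equation}\label{match}
P^b(P^\infty)^{-1}=\mathsf EXF\mathsf E^{-1}=I+\frac{\mathsf q_Ne^{-\lambda}}{L\zeta}E_{12}+\frac{\mathsf p_Ne^{-2\lambda}}{L^2\zeta}\sigma_3+O(L^{-3}).
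\end{equation}

\subsection{Final transformation}

Let $\mathcal R=A\Delta_\infty^{-\sigma_3}SP^{-1}$, where $P$ stands for $P^a$ in $B_a$, for $P^b$ in $B_b$, and for $P^\infty$ elsewhere. Then $\mathcal R\to I$ at infinity. Its jump on the clockwise circle $\partial B_b$ is \eqref{match}. All its other jumps are $I+O(1/N)$, both uniformly and in the integral norm. The small norm theory \cite{DKMVZ} applies, and $\mathcal R$ is given by a Neumann series.

The terms of order $1/L$ in \eqref{match} and in $\mathcal R$ are multiples of $E_{12}$, so their product vanishes. Up to $O(L^{-3})$, the matrix $\mathcal R-I$ outside $B_b$ is therefore the polar part at $b$ of the two explicit terms in \eqref{match}. Since $1/\zeta=1+(b-a)/(x-b)$ and $\lambda(0)=O(L^{-2})$, the coefficient of $1/x$ in $\mathcal Rv^{-\sigma_3/2}$ at infinity is
$$4r\tau\Big[\Big(\frac14+\frac{\mathsf p_N}{L^2}\Big)\sigma_3+\frac{\mathsf q_N}LE_{12}\Big]+O(L^{-3}).$$
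We have $A^{-1}\sigma_3A=i(E_{12}-E_{21})$, and both off-diagonal entries of $A^{-1}E_{12}A$ equal $-i/2$. Undoing the transformations outside $\Pi$ gives
\begin{equation}\label{Y1}
\begin{aligned}
(Y_1)_{12}&=ir\tau\,e^{M\ell}\Delta_\infty^2\Big(1-\frac{2\mathsf q_N}L+\frac{4\mathsf p_N}{L^2}+O(L^{-3})\Big),\\
(Y_1)_{21}&=-ir\tau\,e^{-M\ell}\Delta_\infty^{-2}\Big(1+\frac{2\mathsf q_N}L+\frac{4\mathsf p_N}{L^2}+O(L^{-3})\Big).
\end{aligned}
\end{equation}

\subsubsection{Proof of Theorem \ref{thm:norm}}

By \eqref{reta}, $r\tau/t=1+\sigma L^{-2}+O(L^{-4})$. Combining \eqref{ident}, \eqref{fromY}, \eqref{Y1} and \eqref{nu}, we get
\begin{equation}\label{dstep}
\frac{h_n}{h_{n-d}}=\Big(\frac{r\tau}t\Big)^2\Big(1-\frac{4\nu}{L^2}+O(L^{-5/2})\Big)=1-\frac{4u}{L^2}+O(L^{-5/2}).
\end{equation}

Suppose first that $l\ge1$. In passing from $n-1$ to $n$, the degree $k$ stays the same, and so do $r,\tau,\phi,\ell$. The function $\mathsf w$ is multiplied by $x+O(1/N)$. The Szeg\H{o} function of $x$ is $R(1+\mu v)/(1+v)$. Hence $\Delta_\infty$ is multiplied by $r+O(1/N)$, and $\kappa$ increases by $\artanh v-\artanh(\mu v)+O(v/N)$.

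It follows that $\Lambda$ changes by $O(L^{-5})$, and that $\Lambda(0)$ increases by $(2/d+O(L^{-2}))L^{-5}$. By Lemma~\ref{lem:normal}, $\lambda$ changes by $O(L^{-5})$ and $\sigma_N$ by $O(L^{-3})$. Since $s_N+\frac32\sigma_N^2=L^4\Lambda(0)e^{-\lambda(0)}$, the number $s_N$ increases by $2/(dL)+O(L^{-3})$.

The function $\chi$ is monotone on the real axis near $b$, and it is shifted by $1/N$. So $\omega$ changes by $O(L^{-3})$ in the norm $\|\cdot\|_1$, and $X_1$ changes by $O(L^{-1}\|\omega\|_1+L^{-3})=O(L^{-3/2})$.

Altogether, $\mathsf q_N$ increases by $2\nu/(dL)+O(L^{-3/2})$, and $\mathsf p_N$ changes by $O(1/L)$. The first line of \eqref{Y1} now gives
$$\frac{h_n}{h_{n-1}}=r^2\Big(1-\frac{4\nu}{dL^2}+O(L^{-5/2})\Big)=1-\frac{4u}{dL^2}+O(L^{-5/2}).$$
For $l=0$ we divide \eqref{dstep} by the $d-1$ ratios $h_{n-j}/h_{n-j-1}$, $1\le j<d$, which have just been computed. Since $L^{5/2}$ is a constant multiple of $\sqrt N$, the theorem follows. \qed

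\subsubsection{Proof of Theorem \ref{thm:kernel}}

For $|\xi|\le\Xi/2$ we have
$$\sqrt W\,\mathbf y=e^{M\ell\sigma_3/2}\Delta_\infty^{\sigma_3}A^{-1}\,\mathcal R\,\mathsf E\,\bpsi_\omega(\xi).$$
In this region $\mathcal R$ is analytic with bounded derivative, because its nearby jumps are $I+O(e^{-cL})$. Hence $(\mathcal R\mathsf E)(x')^{-1}(\mathcal R\mathsf E)(x)=I+O(L|x-x'|)$. As $\Xi$ is arbitrary, \eqref{CD} gives, for $x,x'=b+O(L^{-2})$,
\begin{equation}\label{Khat}
\sqrt{W(x)W(x')}\,\widehat K(x,x')=\frac{L^2}{4t}\Big(K\Big(\frac{L^2(x-b)}{4t},\frac{L^2(x'-b)}{4t}\Big)+o(1)\Big).
\end{equation}
We use this for every residue class $l$, taking for $k$ the number of degrees below $n$ in that class. This alters $s$ by $O(1/L)$ only.

Let $\mathsf f_j(z)=(N^{j+1}/(\pi j!))^{1/2}z^je^{-N|z|^2/2}$. By \eqref{ident}, $e^{itM\Im(z^d-z'^d)}K_n(z,z')$ equals
\begin{equation}\label{Ksum}
\sum_{l=0}^{d-1}\sum_{m,m'}\mathcal K_l(m,m')\,\mathsf f_{dm+l}(z)\overline{\mathsf f_{dm'+l}(z')},\qquad\mathcal K_l(m,m')=\frac{\sqrt{W(x_m)W(x_{m'})}}M\widehat K(x_m,x_{m'}).
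\end{equation}
Write $j=dm+l$ and $\chi_j=\chi(x_m)$. The matrix $\sqrt{\chi_j\chi_{j'}}\,\mathcal K_l(m,m')$ is an orthogonal projection, so its entries are bounded by $1$.

We claim that the sum of $|\mathsf f_j(z)|/\sqrt{\chi_j}$ over $|j-N|z|^2|>N^{11/20}$ is smaller than any power of $N$. For $j\le Nb$ we have $\chi_j\ge1/3$, and $\pi|\mathsf f_j|^2/N$ is the Poisson distribution with mean $N|z|^2$. Its tail bound gives the claim in this range. For $j>Nb$ let $b'=(b+|z|^2)/2$, so that $b-b'=b'-|z|^2\ge cL^{-2}$. The function $x^je^{-Nx}$ increases on $(0,b)$, and therefore
$$\frac{|\mathsf f_j(z)|^2}{\chi_j}=\frac{|z|^{2j}e^{-N|z|^2}}{\pi\int_0^bx^je^{-Nx}dx}\le CL^2\Big(\frac{|z|^2}{b'}\Big)^je^{N(b'-|z|^2)}\le CL^2e^{-cL-cL^{-2}(j-Nb)}.$$
This proves the claim.

We may thus restrict \eqref{Ksum} to $|j-N|z|^2|\le N^{11/20}$, and likewise for $j'$. In this range \eqref{Khat} gives $\mathcal K_l=\frac{L^2}{4tM}(K(\xi,\xi')+o(1))$. Write $z=|z|e^{2\pi ip/d}e^{i\theta}$, so that $N|z|^2\theta^2=y^2+o(1)$. Stirling's formula turns the restricted sum over $m$ into a Riemann sum for a Gaussian integral:
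$$\sum_m\mathsf f_{dm+l}(z)=e^{2\pi ipl/d}e^{iN|z|^2\theta}\,\mathsf a\,\big(e^{-y^2}+o(1)\big),\qquad\mathsf a^2=\frac{2RN^{3/2}}{d^2}\sqrt{\frac2\pi}.$$
In the same way $\sum_m|\mathsf f_{dm+l}(z)|=O(\mathsf a)$. The sum over $l$ produces the factor $d\,\delta_{p,p'}$. Since $R/t\to d$,
$$d\cdot\frac{L^2}{4tM}\cdot\mathsf a^2=\frac{dL^2\sqrt N}2\sqrt{\frac2\pi}\,(1+o(1)).$$
This proves the theorem, with $c_N(z)=e^{itM\Im z^d-iN|z|^2\theta}$. \qed

\section{Proof of Theorem \ref{thm:cut}}\label{sec:cut}

We begin with the properties of the function $\mathcal U$ in \eqref{Udef}.

\begin{lemma}\label{lem:U}
The function $\mathcal U$ is continuous. Outside $\Omega$, the function $Q-\mathcal U$ is harmonic, and it equals $2T_c\log|z|+O(1)$ at infinity. We have $\mathcal U>0$ on $\mathbb D_{R_c}\setminus\Omega$ and $\mathcal U<0$ on $(R_c,\infty)$. As $z\to R_c$,
\begin{equation}\label{Ucusp}
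\mathcal U(z)=2(\Im z)^2+O(|z-R_c|^{5/2}),\qquad\log|w|=O(|z-R_c|^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The first two statements hold because $\mathcal S=\bar z$ on $\partial\Omega$ and $\mathcal S=tz^{d-1}+T_c/z+O(z^{-2})$ at infinity.

Outside $\Omega$, the derivative of $\mathcal U$ with respect to $\arg z$ is
$$2\Im(z\mathcal S(z))=2t\big(|w|^d-|w|^{-d}\big)\sin(d\arg w).$$
By symmetry, the sector $0<\arg z<\pi/d$ corresponds to $0<\arg w<\pi/d$, where this is positive. Since $[0,R_c]\subset\Omega$, we obtain $\mathcal U>0$ on $\mathbb D_{R_c}\setminus\Omega$.

For $w=e^\theta$ we have $z-\mathcal S=2\sinh\theta-2t\sinh((d-1)\theta)$. This is negative for $\theta>0$, so $\mathcal U<0$ on $(R_c,\infty)$. For small complex $\theta$ it is $O(\theta^3)$, while $|z-R_c|$ is comparable to $|\theta|^2$. This gives \eqref{Ucusp} outside $\Omega$. Inside $\Omega$ the estimate for $\mathcal U$ holds because $\Im z=O(|z-R_c|^{3/2})$.
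\end{proof}

In particular $\mathbb D=\mathbb D_{R_c}$ is admissible. Let $K_n$ be its kernel, regarded as a function on $\C^2$.

\begin{lemma}\label{lem:mass}
For every admissible $D$, the integral of $K_n(z,z)$ over the symmetric difference $D\triangle\mathbb D$ tends to $0$.
\end{lemma}

\begin{proof}
The number $K_n(z,z)$ is the supremum of $|P(z)|^2e^{-NQ(z)}$ over the polynomials $P$ of degree less than $n$ with norm one in $L^2(\mathbb D,e^{-NQ}dA)$. Fix such a $P$, and let $\mathcal M$ be the larger of $N$ and $\max_\Omega|P|^2e^{-NQ}$. Since $n\le NT_c+CL$, Lemma~\ref{lem:U} and the maximum principle give
\begin{equation}\label{BW}
|P|^2e^{-NQ}\le\mathcal M\,e^{-N\mathcal U}|w|^{CL}\qquad\text{outside }\Omega .
\end{equation}

The entire function $\Phi=Pe^{-N(z^2/2-tz^d/d)}$ satisfies $|P|^2e^{-NQ}=|\Phi|^2e^{-2N(\Im z)^2}$. By \eqref{BW} and \eqref{Ucusp}, $|\Phi|^2\le C\mathcal M$ for $|z-R_c|\le3L^{-2}$. By Theorem~\ref{thm:kernel}, $|\Phi|^2\le CN^{9/10}$ on the segment $[R_c-2L^{-2},R_c-L^{-2}]$. The two constants theorem gives an absolute constant $\epsilon_0\in(0,1)$ such that
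\begin{equation}\label{two}
|\Phi|^2\le C\mathcal M^{1-\epsilon_0}N^{9\epsilon_0/10}\qquad\text{for }|z-R_c|\le L^{-2}.
\end{equation}
The same argument applies at the other cusps.

The points of $\Omega$ farther than $L^{-2}$ from the cusps lie at distance at least $cL^{-2}\ge N^{-1/2}$ from $\partial\mathbb D$. At such points the mean value inequality on a disc of radius $N^{-1/2}$ gives $|P|^2e^{-NQ}\le CN$. Therefore $\mathcal M\le CN+C\mathcal M^{1-\epsilon_0}N^{9\epsilon_0/10}$, and so $\mathcal M\le CN$.

Near $R_c$, the set $D\triangle\mathbb D$ lies in a double wedge $|\Re z-R_c|\le C|\Im z|$. By \eqref{two}, the part with $|z-R_c|\le L^{-2}$ contributes at most
$$CN^{1-\epsilon_0/10}\int_\R|y|e^{-2Ny^2}dy=O(N^{-\epsilon_0/10}).$$
On the rest of the wedge, within a small fixed distance of $R_c$, \eqref{BW} and \eqref{Ucusp} give
$$K_n(z,z)\le CNe^{-cN|z-R_c|^2+CL|z-R_c|^{1/2}}=O(e^{-cL}).$$
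Away from the cusps, $\mathcal U\ge c$ on $D\triangle\mathbb D$, because both sets are admissible. There $K_n(z,z)=O(e^{-cN})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Take the first $n$ orthonormal polynomials of $\mathbb D$. Their Gram matrices on $D\cap\mathbb D$ and on $D\cup\mathbb D$ are $I-G_1$ and $I+G_2$, with $G_1,G_2\ge0$. By Lemma~\ref{lem:mass}, $\operatorname{tr}G_1+\operatorname{tr}G_2\to0$. Andr\'eief's identity gives
$$\frac{Z_n(D\cap\mathbb D)}{Z_n(\mathbb D)}=\det(I-G_1)\to1,\qquad\frac{Z_n(D\cup\mathbb D)}{Z_n(\mathbb D)}=\det(I+G_2)\to1 .$$
The number $Z_n(D)$ lies between the two numerators, so $Z_n(D)/Z_n(\mathbb D)\to1$. The laws for $D$ and for $\mathbb D$ are both obtained by conditioning the law for $D\cup\mathbb D$ on an event whose probability tends to $1$. Their total variation distance therefore tends to $0$.
\end{proof}

\end{document}
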